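\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dv}{div}

\title[Planar SDE\MakeLowercase{s} with incompressible fractional drift]{Planar SDE\MakeLowercase{s} with incompressible fractional drift: the superdiffusive regime and the trapping regime}
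\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a planar SDE with additive Brownian noise whose (distributional) drift is the curl of a fractional Brownian field of Hurst index $H\in(0,1)$. A classical scaling argument predicts that the solution travels a distance $t^{1/(2-H)}$ in time $t$, and this was known only for small $H$.
In the first part we prove the prediction, with matching bounds on all moments, for every $H<H_0$, where $H_0>1/2$. The proof is not perturbative: it derives a Poincar\'e-type inequality, uniform in the diffusivity, from the geometry of the level lines of the field.
In the second part we show that the prediction is false for $H>2/3$, where closed streamlines slow the particle down by a power of $t$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the large-time behaviour of the SDE
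\begin{equation}\label{eq:SDE}
\di X_t=b(X_t)\,\di t+\di W_t,\qquad X_0=0,\qquad b=\nabla^\perp\psi,
\end{equation}
where $X_t\in\R^2$, $W$ is a planar Brownian motion, $\nabla^\perp=(-\partial_2,\partial_1)$, and the stream function $\psi$ is a frozen sample of the fractional Brownian field of Hurst index $H\in(0,1)$. The drift is divergence-free, and it is not a function: locally it belongs to the Besov space $\mathcal C^{-\beta}$ for $\beta>1-H$.

Equations with such drifts have been given a meaning through martingale problems in \cite{FIR,DD,CC,IR}. The leading example in \cite{IR} is a quenched fractional noise with $H>1/2$, regarded as a model for a particle in an irregular medium. For divergence-free drifts the solution can be constructed for every $H$, see Section \ref{ssc:diffusion}. This theory identifies the law of the particle (pathwise uniqueness is a different matter, see \cite{HR}), but it works on a fixed time interval and in a truncated medium. It does not say how far the particle goes.

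The velocity averaged over a disc of radius $R$ is of order $R^{H-1}$. This suggests the superdiffusive law
\begin{equation}\label{eq:pred}
|X_t|\approx t^{1/z},\qquad z:=2-H,
\end{equation}
which is also the outcome of renormalisation group computations, see \cite{BCGL,BG}. Superdiffusive bounds that do not identify the exponent were obtained by resolvent methods in \cite{KO,TV}. The borderline case $H=0$, where the enhancement is logarithmic, is now well understood \cite{CHT,CMOW,ABK1}. The closest result to ours is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK2}, who proved \eqref{eq:pred} in every dimension $d\ge2$, with precise quenched estimates, when $H$ is sufficiently small. Their argument, like the one for gradient drifts in \cite{ABK3}, relies on each scale being a small perturbation of a constant-coefficient operator. We are not aware of a proof or a disproof of \eqref{eq:pred} for \eqref{eq:SDE} outside that perturbative regime.

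\vspace{5pt}
Our main result is Theorem \ref{thm:main}. There is $H_0>1/2$ such that, for every $H\in(0,H_0)$, $p>0$ and $t\ge1$,
\[
c\,t^{p/(2-H)}\le \mathbf E|X_t|^p\le \mathbf E\sup_{s\le t}|X_s|^p\le C\,t^{p/(2-H)},
\]
where $\mathbf E$ averages over $W$ and $\psi$. In particular, $|X_t|$ is of order $t^{2/3}$ when $\psi$ is L\'evy's Brownian field. The same exponent governs exit times and the maximal displacement for almost every $\psi$. As a by-product, a passive scalar in a disc decays at a rate that does not depend on the diffusivity, see Corollary \ref{cor:diss}.

An upper restriction on $H$ cannot be avoided. In Theorem \ref{thm:trap} we show that for $H>2/3$, with probability tending to one,
\[
\sup_{s\le t}|X_s|\le 2\,t^{(1-\alpha)/(2-H)},\qquad \alpha=(3H-2)/20 .
\]
Thus \eqref{eq:pred} breaks down somewhere between $H_0$ and $2/3$. We do not locate the transition (see Remark \ref{rm:threshold}), we do not identify a scaling limit, and our method is confined to dimension two.

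\vspace{5pt}
The mechanism is the following. If transport at some scale were much weaker than predicted, harmonic functions would be almost constant along the level lines of $\psi$, as in the averaging theory of \cite{FW}. These lines are squeezed together at small scales, so such functions have large energy. For $H<H_0$ this energy exceeds what the smaller scales allow, which is a contradiction. The main probabilistic input is therefore a bound on the discrete modulus, in the sense of \cite{Cannon}, of the family of level lines (Theorem \ref{thm:levels}). Its proof adapts the two-cluster argument of \cite{AKN,GGR} and the tortuosity argument of \cite{AB}. The relevance of level lines to planar transport is a classical theme in physics, see \cite{Isi}, and the trapping result uses a commutator estimate in the style of \cite{CET}.

\vspace{5pt}
Here is the plan of the article. Section \ref{sc:prelim} fixes the notation and defines the solution of \eqref{eq:SDE}. Section \ref{sc:levels} studies the level lines of $\psi$. In Section \ref{sc:poincare} we deduce an inequality for harmonic functions that is uniform in the diffusivity. Sections \ref{sc:super} and \ref{sc:trap} treat the superdiffusive and the trapping regime. The classical theorems that we use are stated in Appendix \ref{app}.

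\section{Setting and preliminary results}\label{sc:prelim}

\subsection{Squares and curves}
We write $Q=[0,1]^2$, $B(x,r)$ for an open disc, and $\osc_Af=\sup_Af-\inf_Af$. For $s=2^{-j}$, $j\ge0$, let $\cD_s$ be the set of closed dyadic squares of side $s$. A square $q$ has centre $x_q$, and $\lambda q$ is its concentric dilate. The constants $c,C>0$ may depend on $H$ and on auxiliary exponents, but never on the parameters $K,\ell,\nu,t$. Events indexed by a large number $K$ have \emph{overwhelming probability} if their complements have probability $O(K^{-j})$ for every $j$.

A weight $\theta:\cD_s\to[0,\infty)$ is \emph{admissible} for a family $\Gamma$ of curves if $\sum_{q\cap\gamma\ne\emptyset}\theta_q\ge1$ for every $\gamma\in\Gamma$. We set
\[
\Mod_s\Gamma:=\inf\Big\{\sum_q\theta_q^2:\ \theta\text{ admissible for }\Gamma\Big\}.
\]
If every curve of $\Gamma$ contains a curve of $\bigcup_i\Gamma_i$, then $\Mod_s\Gamma\le\sum_i\Mod_s\Gamma_i$, as one sees by taking the maximum of the weights. For a square $q$ and an interval $I$, let $\Gamma(q,I)$ be the family of curves in $3q\cap\{\psi\in I\}$ that join $q$ to $\partial(3q)$.

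\begin{lemma}\label{lm:submult}
Let $q\in\cD_r$. Then $\Mod_s\Gamma(q,I)\le C$ for $s\le r$. For $s'\le s\le r/8$,
\[
\Mod_{s'}\Gamma(q,I)\le C\,\Mod_s\Gamma(q,I)\max_{p\in\cD_s,\ p\cap3q\ne\emptyset}\Mod_{s'}\Gamma(p,I).
\]
\end{lemma}
\begin{proof}
For the first bound, give the weight $s/r$ to the squares meeting $3q$. For the second, let $\theta$ be admissible for $\Gamma(q,I)$ at scale $s$, and let $\theta^p$ be admissible for $\Gamma(p,I)$ at scale $s'$ and carried by the squares meeting $3p$. A curve of $\Gamma(q,I)$ that meets $p$ contains a curve of $\Gamma(p,I)$. Hence $\sum_p\theta_p\theta^p$ is admissible, and the supports of the $\theta^p$ have bounded overlap.
\end{proof}

\subsection{The stream function}
The field $\psi$ is continuous, centred and Gaussian, with $\E(\psi(x)-\psi(y))^2=|x-y|^{2H}$. Its law is denoted by $\mathbb P$. Additive constants do not affect \eqref{eq:SDE}, and we take $\psi(0)=0$ unless otherwise stated. Up to constants,
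\begin{equation}\label{eq:scaling}
-\psi\quad\text{and}\quad s^{-H}\psi(x+s\,\cdot)\quad\text{have the same law as }\psi .
\end{equation}
Let $|x-y|\le r$ and $|x'-y'|\le r'\le r$, and let $\varkappa$ be the absolute value of the covariance of $r^{-H}(\psi(x)-\psi(y))$ and $r'^{-H}(\psi(x')-\psi(y'))$. This covariance is a second difference of $|\cdot|^{2H}$, which gives
\begin{equation}\label{eq:cov}
\varkappa\le C(r'/r)^{H\wedge(1-H)},\qquad\text{and}\qquad \varkappa\le C\big(r/|x-x'|\big)^{2-2H}\ \text{ if }|x-x'|\ge4r .
\end{equation}

We will need to modify $\psi$ locally. Fix a smooth $\varphi_Q:\R^2\to[0,1]$ that equals $1$ on $9Q$ and is supported in the interior of $11Q$. For $q\in\cD_s$ put $\varphi_q(x)=s^H\varphi_Q(x_Q+(x-x_q)/s)$.

\begin{lemma}\label{lm:bumps}
There is $\kappa>0$ such that, up to an additive constant, $\psi$ can be realised as $\psi'+\kappa\sum_q\xi_q\varphi_q$. Here the sum runs over all dyadic squares of side at most $1$, and the $\xi_q$ are independent standard Gaussian variables, independent of a continuous Gaussian field $\psi'$ with $\psi'(0)=0$.
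\end{lemma}
\begin{proof}
The Cameron--Martin norm of $\psi$ is a multiple of the norm of $\dot H^{1+H}(\R^2)$. Let $a=(a_q)$ be finitely supported, let $a^j$ be its restriction to $\cD_{2^{-j}}$, and put $f_j=\sum_q a^j_q\varphi_q$. Interpolating between $L^2$ and $\dot H^2$, we get $\|f_j\|_{\dot H^{1+H\pm\delta}}\le C2^{\pm j\delta}|a^j|$ for small $\delta>0$. Hence $|\langle f_i,f_j\rangle_{\dot H^{1+H}}|\le C2^{-\delta|i-j|}|a^i||a^j|$, and so $\|\sum_q a_q\varphi_q\|_{\dot H^{1+H}}\le C|a|$. By duality, for small $\kappa$ the covariance of the increments of $\kappa\sum_q\xi_q\varphi_q$ is dominated by that of $\psi$. The difference defines $\psi'$, which is continuous by Kolmogorov's criterion.
\end{proof}

\subsection{The diffusion}\label{ssc:diffusion}
For $\nu>0$ consider the operator
\[
\cL_\nu u:=\dv(\nu\nabla u-\psi\nabla^\perp u)=\nu\Delta u+\nabla^\perp\psi\cdot\nabla u .
\]
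It is uniformly elliptic on every disc. By Theorem \ref{thm:aronson} it generates a diffusion, defined a priori up to explosion, and the solution of \eqref{eq:SDE} is by definition this diffusion for $\nu=1/2$. If $H>1/2$, then until it leaves any given disc it agrees in law with the solution of the martingale problem of \cite{IR} for a truncation of $\psi$. Indeed both are limits of solutions with mollified drifts, see \cite[Theorem 4.3]{IR}.

We denote by $P_x,E_x$ the law of the diffusion started at $x$ for a fixed $\psi$, and by $\tau_U$ its exit time from $U$. We write $\mathbf P=\E P_0$, with expectation $\mathbf E$. By \eqref{eq:scaling}, if $X$ solves \eqref{eq:SDE} then
\begin{equation}\label{eq:rescale}
(R^{-1}X_{R^zt})_{t\ge0}\ \text{ is the diffusion with }\nu=R^{-H}/2\text{ in the field }R^{-H}\psi(R\,\cdot),
\end{equation}
and this field has the same law as $\psi$.

\begin{lemma}\label{lm:exit}
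Let $U$ be a disc, let $\chi\in C_c^\infty(U)$ take values in $[0,1]$, and suppose that $\cL_\nu\chi=\dv V$ with $V\in L^2(U)$. Then
\[
\int_{\{\chi=1\}}P_x(\tau_U\le t)^2\,\di x\le\frac t{2\nu}\int_U|V|^2 .
\]
\end{lemma}
\begin{proof}
The function $y(t,x)=E_x[\chi(X_t);t<\tau_U]-\chi(x)$ solves $\partial_ty=\cL_\nu y+\dv V$ with zero initial and boundary values. Therefore $\frac12\partial_t\|y\|_2^2\le-\nu\|\nabla y\|_2^2+\|V\|_2\|\nabla y\|_2\le\|V\|_2^2/(4\nu)$. On $\{\chi=1\}$ we have $-y\ge P_x(\tau_U\le t)$.
\end{proof}

\begin{remark}\label{rm:stationary}
Apply Lemma \ref{lm:exit} to a cut-off function between $B(0,R)$ and $B(0,2R)$. Then $\E\int|V|^2\le C_\nu R^{2H}=o(R^2)$. As $b$ is stationary, the probability of explosion is zero. The same is true of the adjoint process, which corresponds to $-\psi$, so Lebesgue measure is invariant. Consequently $X$ has stationary increments under $\mathbf P$.
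\end{remark}

\section{Level lines of the stream function}\label{sc:levels}

In this section $H\le3/5$. We show that the long curves along which $\psi$ is almost constant must share many small squares. There are three reasons for this: such curves are tortuous, there are few of them at a given level, and they rarely branch. We begin with the first one, which is needed only to reach $H\ge1/2$.

\begin{lemma}\label{lm:tort}
There is an absolute constant $c_0\in(0,1/5)$ with the following property. Put $D=1+c_0$ if $H\in[2/5,3/5]$, and $D=1$ if $H<2/5$. With overwhelming probability, every curve in $9Q$ of diameter at least $1$ on which $\psi$ oscillates by at most $K^{-H/2}$ has length at least $K^{D-1}$.
\end{lemma}
\begin{proof}
We may assume $H\in[2/5,3/5]$, and all the constants below are uniform in this range. Let $m$ be a large integer to be fixed, $n=m^4$ and $k=\lfloor\log K/(9\log n)\rfloor$. Let $\gamma$ be a curve as in the statement. A \emph{$j$-arc} is a piece of $\gamma$ that runs from some point until it first reaches distance $n^{-j}$ from that point. Cut a $j$-arc into consecutive $(j+1)$-arcs, its children, and discard the incomplete last piece. There are at least $n$ children, and we call the arc \emph{straight} if there are exactly $n$.

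A straight $j$-arc lies in the ellipse with foci at its endpoints and major axis $(n+3)n^{-j-1}$. Hence every point of its chord is within $Cm^{-2}n^{-j}$ of the arc. Round the endpoints to the lattice $m^{-2}n^{-j}\Z^2$, let $x_0,\dots,x_m$ be equally spaced on the rounded chord, and put
\[
Y=(mn^{j})^{H}\sum_{i=1}^m|\psi(x_i)-\psi(x_{i-1})|,\qquad
Y'=(m^2n^{j})^{H}\sum_{i=0}^m\osc_{B(x_i,Cm^{-2}n^{-j})}\psi .
\]
For a straight arc with $j\le2k$ and large $K$ we have $Y\le2m^{-H}Y'+1$. For a deterministic chord, on the other hand, $\E Y\ge cm$ and $\E Y'\le Cm$.

Call a $k$-arc \emph{bad} if some line of its descendants, in generations $k,\dots,2k-1$, contains at least $k/2$ straight arcs. Fix an integer $J$, and suppose that $\gamma$ has $J$ bad arcs at mutual distances at least $1/(10J)$. This yields a set of between $Jk/2$ and $Jk$ rounded chords, out of at most $n^{CJk}$ deterministic possibilities, for which $\sum Y\le2m^{-H}\sum Y'+Jk$.

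For a fixed set of chords, $\sum Y$ and $\sum Y'$ are suprema of sums of normalised increments of $\psi$, and we bound the variance of such a sum by \eqref{eq:cov}. One chord contributes at most $C\sum_{i,i'}(1+|i-i'|)^{-4/5}\le Cm^{6/5}$. Two chords of generations $j<j'$ in the same line contribute at most $Cm^2n^{-2(j'-j)/5}$. Different lines contribute $o(1)$ in total as $K\to\infty$. So the variance is at most $CJkm^{6/5}$. By Theorem \ref{thm:conc}, for large $m$ the inequality above has probability at most $C\exp(-cJkm^{4/5})$. We fix $m$ so large that the union over all possibilities has probability at most $e^{-Jk}$.

Outside this event, the bad arcs of $\gamma$ lie in fewer than $J$ discs of radius $1/(9J)$. Then $\gamma$ has a piece of diameter at least $1/(2J)$ that avoids these discs, and this piece contains at least $n^k/(5J)$ consecutive $k$-arcs, none of them bad. Each has at least $n^k(1+1/n)^{k/2}$ descendants in generation $2k$, because a uniformly random descent reaches any given one with probability at most $n^{-k}(1+1/n)^{-k/2}$. The length of $\gamma$ is thus at least $(1+1/n)^{k/2}/(5J)$. For large $K$ this exceeds $K^{c_0}$, where $c_0=\log(1+1/n)/(20\log n)$. Since $J$ is arbitrary, the proof is complete.
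\end{proof}

From now on we use the realisation of $\psi$ given by Lemma \ref{lm:bumps}. We fix $\delta\in(0,1/10)$, we let $K$ be a large power of $2$, and we set $\eta=K^{-7}$ and $A_0=11/H$. A square $q\in\cD_s$ is \emph{tame} if $\osc_q\psi\le(\log K)^{1/10}s^H$.

\begin{definition}
The field is \emph{regular} if the following conditions hold.
\begin{itemize}
\item[(a)] $|\xi_q|\le(\log K)^{3/5}$ for all dyadic $q\subset9Q$ with side in $[K^{-A_0},1/2]$.
\item[(b)] $|\psi(x)-\psi(y)|\le(\log K)|x-y|^{3H/4}$ for $x,y\in9Q$.
\item[(c)] Every dyadic $q\subset9Q$ with side $s\in[K^{-A_0},K^{-\delta}]$ is contained in a tame dyadic square of side at most $s^{1-H/10}$.
\item[(d)] The conclusion of Lemma \ref{lm:tort} holds.
\end{itemize}
\end{definition}

\begin{lemma}\label{lm:regular}
The field is regular with overwhelming probability.
\end{lemma}
\begin{proof}
Items (a) and (b) follow from Gaussian tail bounds. For (c), let $p_1,\dots,p_k$ be the dyadic squares containing $q$ whose sides $s_i$ lie in $[s,s^{1-H/10}]$, so that $k\ge c\log K$. The variable $Y=\sum_is_i^{-H}\osc_{p_i}\psi$ has mean at most $Ck$. By \eqref{eq:cov} it is a supremum of centred Gaussian variables of variance at most $Ck$. If no $p_i$ is tame then $Y\ge k(\log K)^{1/10}$, which by Theorem \ref{thm:conc} has probability at most $C\exp(-c(\log K)^{6/5})$. A union bound over $q$ concludes.
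\end{proof}

In the next three lemmata part of the randomness is frozen. Let $\mathcal J$ consist of $Q$ and of the dyadic squares contained in $9Q$ with side at most $1/2$, and suppose that
\begin{equation}\label{eq:frozen}
\psi=f+\kappa\sum_{q\in\mathcal J}\xi_q\varphi_q,\qquad f\text{ deterministic and continuous.}
\end{equation}
The bounds will be uniform in $f$ and in the levels involved. Notice that on $9Q$ the effect of $\xi_Q$ is to add a constant to $\psi$.

Fix $a\in\R$. A \emph{road} is a curve in $\{\psi\ge a+\eta\}$. The \emph{shell} of a square $q$ is $5q\setminus\operatorname{int}(3q)$. A \emph{leaf} of $q$ is a component of the intersection of $\{\psi>a\}$ with the shell that contains a road from $\partial(3q)$ to $\partial(5q)$. The number $N(q)$ of leaves is finite by uniform continuity. A \emph{cluster} of $q$ is a component of $\{\psi>a\}\cap5q$ that contains a leaf.

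\begin{lemma}\label{lm:AKN}
Assume \eqref{eq:frozen}. Let $q\in\cD_r$ with $5q\subset9Q$, and let $K^{-A_0}\le s\le r/16$. Denote by $T(q,s)$ the number of tame squares $p\in\cD_s$, $p\subset q$, that meet two different clusters of $q$ and satisfy $|\xi_p|\le(\log K)^{3/5}$. Then, with the convention $0/0=0$,
\[
\E\big[T(q,s)/N(q)\big]\le K^{o(1)}s^{-1+H/2}.
\]
\end{lemma}
\begin{proof}
Split the squares $p$ into $144$ classes so that the squares $11p$ within a class are disjoint. It is enough to count in one class. Let $\E'$ be the expectation over the variables $\xi_p$ of this class, the others being fixed. The leaves do not depend on these variables.

Call $p$ \emph{active} if $|\psi(x_p)-\kappa\xi_ps^H-a|\le s^H\log K$. This does not depend on the variables of the class either. A square counted by $T$ contains a point where $\psi=a$, so it is active. Integrating over $\xi_Q$, we see that the number $n$ of active squares satisfies $\E n\le Cs^{H-2}\log K$.

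For a leaf $y$, let $I_p(y)$ indicate that the cluster of $y$ meets $11p$. Stopping paths when they first reach $11p$ shows that $I_p(y)$ does not depend on $\xi_p$. Let $p\ne p'$. If the cluster of $y$ meets $11p\cup11p'$, it reaches one of the two squares, say $11p$, before the other. In that case $I_p(y)=1$ whatever $\xi_p$ and $\xi_{p'}$ are, and $I_p(y)I_{p'}(y)$ does not depend on $\xi_{p'}$. Thus the variables $I_p(y)\xi_p$ are orthogonal, and $\E'(\sum_{p\text{ active}}I_p(y)\xi_p)^2\le n$. Let $m_p$ be the number of clusters meeting $11p$. Choosing one leaf in each cluster, we obtain
\begin{equation}\label{eq:AKN}
\Big|\E'\sum_{p\text{ active}}m_p\xi_p\Big|\le\sum_y\E'\Big|\sum_{p\text{ active}}I_p(y)\xi_p\Big|\le N(q)\sqrt n .
\end{equation}

Now fix all the variables except $\xi_p$. The set of leaves with $I_p(y)=1$ is fixed, and clusters can only merge as $\xi_p$ increases. So $m_p$ is a non-increasing step function of $\xi_p$, and $-\int m_p(t)\,t\,\phi(t)\,\di t$ is the sum of the sizes of its jumps weighted by the standard Gaussian density $\phi$.

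Suppose that $p$ is counted by $T$ when $\xi_p=t$, and put $M=\kappa^{-1}(\log K)^{1/10}$. For $\xi_p=t+M$ the square $p$ lies in $\{\psi>a\}$, so two clusters have merged. Hence $m_p$ has a jump in $[t,t+M]$, and since $|t|\le(\log K)^{3/5}$,
\[
-\int m_p(t')\,t'\phi(t')\,\di t'\ge\phi(|t|+M)\ge K^{-o(1)}\,\mathbb P(|\xi_p|\ge|t|).
\]
Take $|t|$ as small as possible. We find that the conditional probability that $p$ is counted is at most $-K^{o(1)}\E'[m_p\xi_p]$. We sum over active $p$, use \eqref{eq:AKN}, divide by $N(q)$ and take expectations.
\end{proof}

\begin{lemma}\label{lm:leaves}
Assume \eqref{eq:frozen}, and fix a dyadic square $q$ with $5q\subset9Q$. For large $K$, the probability that the field is regular and $N(q)>K^{2\delta}$ is at most $K^{-\delta H/15}$.
\end{lemma}
\begin{proof}
Suppose that the field is regular, and let $r$ be the side of $q$. Choose a road crossing the shell in each leaf. For $\varrho\in[1.9r,2.1r]$, mark one point of each road on the contour $\{|x-x_q|_\infty=\varrho\}$. By (b) the marked points are at mutual distances at least $K^{-10/H}$. In particular $N(q)\le K^{A_0}$.

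Let $s_0$ be the largest dyadic number not exceeding $K^{-\delta}$, and use half-open squares to locate points. At most $C/s_0$ marked points are alone in their square of side $s_0$. For every other marked point, consider the smallest dyadic square that contains it and a second marked point. Its side lies in $[K^{-A_0},s_0]$, and each square arises from at most four points. A square of side $s$ meets the contour for a fraction at most $Cs$ of the values of $\varrho$. Averaging over $\varrho$ gives
\[
N(q)\le CK^\delta+C\sum_{K^{-A_0}\le s\le s_0}s\,T_0(s),
\]
where $T_0(s)$ is the number of squares in $\cD_s$ that meet one of the contours and two of the roads.

By (c), such a square lies in a tame square $p$ of side $s'\in[s,s^{1-H/10}]$. In turn $p$ lies in one of the boundedly many $q'\in\cD_{r/16}$ that meet the contours. The square $5q'$ is contained in the interior of the shell of $q$. So the two roads cross the shell of $q'$, and $p$ meets two different clusters of $q'$. Therefore $T_0(s)\le\sum_{s'}(s'/s)^2\sum_{q'}T(q',s')$.

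By Lemma \ref{lm:AKN} and Markov's inequality, outside an event of probability $K^{-\delta H/10+o(1)}$ we have $T(q',s')\le K^{\delta H/10}s'^{-1+H/2}N(q')$ for all $q'$ and $s'$. Moreover $s(s'/s)^2s'^{-1+H/2}\le s^{H/3}$. Hence, for large $K$,
\[
N(q)\le CK^\delta+K^{-\delta H/5}\max_{q'}N(q').
\]
We iterate this inequality $\lceil5A_0/(\delta H)\rceil$ times, which involves a bounded number of squares, and end with the bound $N\le K^{A_0}$.
\end{proof}

\begin{lemma}\label{lm:local}
Assume \eqref{eq:frozen}. Let $h\in\R$ and $I=[h-\eta,h+\eta]$. For large $K$, the probability that the field is regular and $\Mod_{1/K}\Gamma(Q,I)>K^{-D+5\delta}$ is at most $K^{-\delta H/20}$.
\end{lemma}
\begin{proof}
Let $S=[1,2]\times[-2,3]$. By a \emph{crossing} we mean a simple arc in $[1,2]\times[-1,2]$, contained in $\{\psi\in I\}$, that joins the vertical sides of $S$ and meets them only at its endpoints. Every curve of $\Gamma(Q,I)$ contains a crossing, or an analogous arc for one of three rotated copies of $S$. So it suffices to bound the modulus of the crossings.

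\emph{Step 1: few components.} Take $a=h-3\eta$. Each crossing is a road, and it crosses the shell of one of boundedly many squares $q\in\cD_{1/16}$ with $5q\subset S$. By Lemma \ref{lm:leaves} we may therefore assume that at most $CK^{2\delta}$ components of $\{\psi>h-3\eta\}\cap S$ contain a crossing. The same applies to $\{\psi<h+3\eta\}\cap S$, by symmetry. By Theorem \ref{thm:PB}, two points that lie in the same component of each of these two sets lie in the same component of the band $\{|\psi-h|<3\eta\}\cap S$. Thus the crossings lie in at most $CK^{4\delta}$ components of the band.

\emph{Step 2: no branching.} Consider the grid $K^{-1}\Z^2\cap S$. Say that a level $h'$ is \emph{critical} for three grid points if some continuum in $S\cap\{|\psi-h'|\le3\eta\}$ separates them pairwise in $S$. Two disjoint continua $L,L'$ cannot both separate the same three points pairwise. Indeed $L'$ lies in one component of $S\setminus L$, and two of the points are joined through their own components and $L$ without meeting $L'$. So the critical levels of a triple lie in an interval of length $6\eta$.

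Changing $\xi_Q$ translates this interval. Hence, outside an event of probability $CK^6\eta=C/K$, the level $h$ is critical for no triple, and $|\psi-h|>3\eta$ at all grid points.

\emph{Step 3: conclusion.} For a crossing $\gamma$, let $S_\gamma$ be the set of grid points below $\gamma$. If $\gamma$ and $\gamma'$ lie in the same component of the band, then $S_\gamma=S_{\gamma'}$. Otherwise some grid point is below one of them and above the other. The union of $\gamma$, $\gamma'$ and a path joining them in the band then separates pairwise this point, a top corner and a bottom corner of $S$, contrary to Step 2.

Thus all the crossings in one component meet every grid edge that has exactly one endpoint in $S_\gamma$. These edges separate the top of the grid from its bottom, so their dual edges contain a path from left to right. This path stays within $2/K$ of $\gamma$. By (b), $\psi$ oscillates on it by at most $K^{-H/2}$, and by (d) it has $M\ge K^D$ edges. For each of the $M$ corresponding grid edges, give the weight $4/M$ to a square of $\cD_{1/K}$ containing it. This shows that the crossings in one component have modulus at most $CK^{-D}$. We sum over the components.
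\end{proof}

We now return to the fractional Brownian field. Independence improves the probability in Lemma \ref{lm:local} enough to treat all levels at once.

\begin{proposition}\label{pr:onestep}
With overwhelming probability, $\Mod_{1/K}\Gamma(Q,I)\le K^{-D+6\delta}$ for every interval $I$ of length at most $K^{-8}$.
\end{proposition}
\begin{proof}
Let $s$ be dyadic with $K^{-\delta H/100}\le s<2K^{-\delta H/100}$, and put $K'=Ks$. We rescale each $q\in\cD_s$, $q\subset3Q$, to $Q$ as in \eqref{eq:scaling}, and use the preceding notions with $K'$ in place of $K$. With overwhelming probability all the rescaled fields are regular and $|\psi|\le K-1$ on $3Q$. It is then enough to consider the polynomially many intervals $I=[h-K^{-7},h+K^{-7}]$ with $h\in K^{-8}\Z\cap[-K,K]$. After rescaling they have half-length at most $K'^{-7}$.

Fix such an $I$. Call $q$ \emph{bad} if its rescaled field is regular and $\Mod_{1/K}\Gamma(q,I)>K'^{-D+5\delta}$. Take $m$ squares at mutual distances at least $30s$. Condition on $\psi'$ and on all the variables $\xi_p$ outside their $m$ families $\mathcal J$. The $m$ fields are then independent on the relevant regions, and each has the form \eqref{eq:frozen}. By Lemma \ref{lm:local}, the probability that there exist $m$ bad squares so separated is at most $(Cs^{-2}K'^{-\delta H/20})^m\le K^{-m\delta H/50}$.

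For large $K$, every curve of $\Gamma(Q,I)$ meets $m$ separated squares. Outside the above event it therefore contains a curve of $\Gamma(q,I)$ for some $q$ that is not bad. So $\Mod_{1/K}\Gamma(Q,I)\le Cs^{-2}K'^{-D+5\delta}\le K^{-D+6\delta}$. As $m$ is arbitrary, the claim follows.
\end{proof}

Let $\Gamma^\ell(q)$ be the family of curves in $3q$, joining $q$ to $\partial(3q)$, on which $\psi$ oscillates by at most $\ell^H$. The following is the main result of the section.

\begin{theorem}\label{thm:levels}
Let $H\le3/5$ and $\eps>0$. For dyadic $\ell\to0$, with overwhelming probability in $1/\ell$,
\[
\Mod_\ell\Gamma^\ell(Q)\le\ell^{D-H-\eps}.
\]
\end{theorem}
\begin{proof}
Choose $K$ with $\ell^{-\delta}\le K<2\ell^{-\delta}$, and let $n$ be the largest integer with $2\ell^HK^{(n-1)H}\le K^{-8}$. For small $\delta$ we have $1\le n\le C$ and $\ell\le K^{-n}\le C\ell K^{8/H}$. By \eqref{eq:scaling}, with overwhelming probability the conclusion of Proposition \ref{pr:onestep} holds, after rescaling, in every dyadic square $q\subset9Q$ of side $1,K^{-1},\dots,K^{1-n}$. Then Lemma \ref{lm:submult} gives
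\[
\Mod_\ell\Gamma(Q,I)\le CK^{-n(D-6\delta)}\le\ell^{D-C'\delta}
\]
for every interval $I$ of length $2\ell^H$, with $C'$ depending only on $H$. We may also assume $\osc_{3Q}\psi\le\ell^{-\delta}$. Then $\Gamma^\ell(Q)$ is covered by $C\ell^{-H-\delta}$ of the families $\Gamma(Q,I)$, and it remains to take $\delta$ small.
\end{proof}

\section{A Poincar\'e-type inequality}\label{sc:poincare}

In this section we bound the oscillation of an $\cL_\nu$-harmonic function by its dissipation $\nu\int|\nabla u|^2$, with a constant that does not deteriorate as $\nu\to0$. We set $H_0:=(1+c_0)/2$, and make the following assumption here and in Section \ref{sc:super}.

\begin{assumption}\label{ass:H}
$0<H<H_0$. In particular $2H<D$.
\end{assumption}

A \emph{harmonic pair} in an open set is a map $F=(u,v)\in H^1_{loc}$ such that
\begin{equation}\label{eq:pair}
\nabla v=\psi\nabla u+\nu\nabla^\perp u .
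\end{equation}
Locally, $\cL_\nu u=0$ if and only if $u$ has such a conjugate $v$. We put $\cE(A)=\nu\int_A|\nabla u|^2$. Since $\det\nabla F=\nu|\nabla u|^2$, the area of $F(A)$ is at most $\cE(A)$. For $q\in\cD_s$ define
\[
e(q)=\osc_{3q}\big(v-\psi(x_q)u\big),\qquad \Omega(q)^2=s^H(\osc_{3q}u)^2+s^{-H}e(q)^2,\qquad \cR_\nu(q)=\sup\frac{\Omega(q)^2}{\cE(9q)},
\]
where the supremum is over non-constant harmonic pairs in the interior of $9q$. Adding a constant $h$ to $\psi$ replaces $v$ by $v+hu$ and leaves $\cR_\nu$ unchanged. By \eqref{eq:scaling},
\begin{equation}\label{eq:Rscaling}
\cR_\nu(q)\ \text{ has the same law as }\ \cR_{\nu s^{-H}}(Q).
\end{equation}

Every linear combination $\zeta$ of $u$ and $v$ satisfies the maximum principle, see Theorem \ref{thm:stoilow}. Integrating along the contours that surround $3q$ therefore gives $(\osc_{3q}\zeta)^2\le C\int_{9q}|\nabla\zeta|^2$. In particular
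\begin{equation}\label{eq:trivial}
(\osc_{3q}u)^2\le C\nu^{-1}\cE(9q),\qquad \cR_\nu(Q)\le C\nu+C\nu^{-1}\big(1+(\osc_{9Q}\psi)^2\big).
\end{equation}

Fix $\eps=\frac18\min(H,D-2H)$. We call a dyadic number $\ell$ \emph{good} if $|\psi(x)-\psi(y)|\le\ell^{-\eps}|x-y|^{H/2}$ on $9Q$ and $\Mod_\ell\Gamma^\ell(Q')\le\ell^{D-H-\eps}$ for the nine squares $Q'\in\cD_1$ contained in $3Q$. The next statement is deterministic.

\begin{proposition}\label{pr:det}
There are an integer $A$ and $\ell_0>0$, depending only on $H$, such that if $\ell\le\ell_0$ is good then, for every $\nu>0$,
\[
\cR_\nu(Q)\le\ell^{-A}+\max\big\{s^\eps\cR_\nu(q):\ \ell^A\le s\le\ell,\ q\in\cD_s,\ q\subset7Q\big\}.
\]
\end{proposition}
\begin{proof}
We take $\psi(x_Q)=0$, so that $|\psi|\le C\ell^{-\eps}$ on $9Q$. Fix an integer $j\ge44/H$ and put
\[
w=\ell^4,\qquad s_0=\ell^j,\qquad\rho=\ell^9s_0,\qquad s_1=\ell^A,
\]
where $A$ is sufficiently large in terms of $j$. Throughout, $\ell$ is small.

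\emph{Step 1: normalisation.} Suppose that a harmonic pair $F$ violates the inequality. Let $\zeta$ be whichever of $u,v$ has the larger oscillation on $3Q$, and multiply $F$ by a constant so that $\osc_{3Q}\zeta=1$. Then $\Omega(Q)^2\le2$, and hence $\cE(9Q)\le2\ell^A$. For $s_1\le s\le\ell$, summing over the $q\in\cD_s$ contained in $7Q$, we also get $\sum_q\Omega(q)^2\le Cs^{-\eps}$. It follows that
\begin{equation}\label{eq:sums}
\sum_qe(q)^2\le Cs^{H-\eps},\qquad\sum_q(\osc_{3q}\zeta)^2\le C\ell^{-2\eps}s^{-H-\eps}.
\end{equation}

\emph{Step 2: a nested family of level lines of $\zeta$.} Choose $x^-,x^+\in3Q$ with $\zeta(x^+)-\zeta(x^-)=1$. Put $n=1/\rho$ and $t_k=\zeta(x^-)+(k-\vartheta)\rho$ for $1\le k\le n$, with $\vartheta\in(0,1)$ to be chosen. The set $F(7Q)$ has area at most $2\ell^A$. By Fubini's theorem and Theorem \ref{thm:stoilow}, we can choose $\vartheta$ with the following two properties. Each set $\{\zeta=t_k\}\cap7Q$ is a finite disjoint union of arcs that meet $\partial(7Q)$ exactly at their endpoints. The image under $F$ of each such arc has diameter at most $4\ell^A/\rho$.

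Let $U_k$ be the component of $\{\zeta<t_k\}\cap7Q$ containing $x^-$, and let $O_k$ be the component of $7Q\setminus\overline{U_k}$ containing $x^+$. The relative boundary of $O_k$ is one of the arcs, which we call $\gamma_k$. We have $\overline{O_{k+1}}\subset O_k$. So the indices $k$ for which $\gamma_k$ meets a given connected set form an interval. Each $\gamma_k$ meets $3Q$ and $\partial(7Q)$.

\emph{Step 3: most $\gamma_k$ are almost level lines of $\psi$.} Let $P\in\cD_w$ meet $5Q$, and consider the contours $\{|x-x_P|_\infty=r\}$ with $r\in[w,2w]$. A square of side $s\le s_0$ meets them for a fraction at most $Cs/w$ of the values of $r$, and there are at most $C(w/s)^2$ such squares. By \eqref{eq:sums}, the Cauchy--Schwarz inequality and averaging over $r$, one of these contours, say $\sigma$, satisfies
\begin{gather}
\sum_{s_1\le s\le s_0}\ \sum_{q\in\cD_s,\ q\cap\sigma\ne\emptyset}e(q)\le Cs_0^{H/4}\le C\ell^{11},\label{eq:contour1}\\
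\sum_{q\in\cD_{s_1},\ q\cap\sigma\ne\emptyset}(\osc_{3q}\zeta)^2\le Cw^{-1}\ell^{-2\eps}s_1^{1/4}<\rho^2.\label{eq:contour2}
\end{gather}

If $\gamma_k$ and $\gamma_{k+1}$ both meet $P$, then both meet $\sigma$. We can then choose an arc $\sigma_k\subset\sigma$ joining them whose interior lies in $O_k\setminus\overline{O_{k+1}}$. These arcs have disjoint interiors. By \eqref{eq:contour2} each is longer than $s_1$. If the length of $\sigma_k$ lies in $(s/2,s]$ with $s\le s_0$, choose $q_k\in\cD_s$ meeting $\sigma_k$. Then $\sigma_k\subset3q_k$, and each square is chosen at most $C$ times.

Among the indices $k$ for which $\gamma_k$ meets $P$, we discard the largest one, those for which $\sigma_k$ is longer than $s_0$, and those for which $e(q_k)>\ell^2\rho$. By \eqref{eq:contour1} their number is at most
\[
1+Cw/s_0+C\ell^9/\rho\le C\ell^9n .
\]
There are $C\ell^{-8}$ squares $P$. Hence at least $n/2$ indices are never discarded.

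Let $k$ be one of them. Let $(\Delta u,\Delta v)$ be the difference between the values of $F$ at a fixed point of $\gamma_{k+1}$ and at a fixed point of $\gamma_k$. By Step 2, changing these points alters the difference by at most $8\ell^A/\rho$. Given $x\in\gamma_k\cap5Q$, we use a square $P\ni x$ and the endpoints of the corresponding arc $\sigma_k$. The centre $x'$ of $q_k$ then satisfies
\[
|x-x'|\le Cw,\qquad|\Delta v-\psi(x')\Delta u|\le2\ell^2\rho .
\]
One of $\Delta u,\Delta v$ equals $\rho$, so in either case $|\Delta u|\ge c\,\ell^\eps\rho$. Therefore
\[
|\psi(x)-\Delta v/\Delta u|\le C\ell^{2-\eps}+C\ell^{-\eps}w^{H/2}\le\tfrac12\ell^H .
\]
The quotient $\Delta v/\Delta u$ does not depend on $x$. So $\gamma_k$ contains a curve of $\Gamma^\ell(Q')$ for one of the nine squares $Q'$.

\emph{Step 4: conclusion.} Let $\theta$ be a weight on $\cD_\ell$, carried by the squares meeting $5Q$, that is admissible for the nine families and satisfies $\sum\theta_q^2\le10\,\ell^{D-H-\eps}$. A square $q$ meets at most $1+n\osc_q\zeta$ of the curves $\gamma_k$. By Step 3 and \eqref{eq:sums},
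\[
\frac12\le\sum_q\theta_q(\rho+\osc_q\zeta)\le C\ell^{(D-H-\eps)/2}\,\ell^{-\eps-(H+\eps)/2}=C\ell^{(D-2H-4\eps)/2}.
\]
Since $D-2H\ge8\eps$, this is impossible for small $\ell$.
\end{proof}

\begin{theorem}\label{thm:poincare}
Under Assumption \ref{ass:H}, $\sup_{0<\nu\le1}\E\,\cR_\nu(Q)^p<\infty$ for every $p\ge1$.
\end{theorem}
\begin{proof}
We may assume $p\ge4/\eps$. Let $\ell_1\le\ell_0$ be a small constant, and let $\ell$ be the largest good dyadic number not exceeding $\ell_1$. By Theorem \ref{thm:levels} and the Gaussian tails of the H\"older norm, $1/\ell$ has moments of all orders.

If $\nu>\ell^{AH}$, then $\cR_\nu(Q)\le C\ell^{-A-1}$ by \eqref{eq:trivial}. Otherwise we apply Proposition \ref{pr:det}, in which only scales with $\nu s^{-H}\le1$ appear. For $\nu_0>0$ put $M=\sup_{\nu_0\le\nu\le1}\|\cR_\nu(Q)\|_{L^p}$, which is finite by \eqref{eq:trivial}. There are at most $Cs^{-2}$ squares at scale $s$, so \eqref{eq:Rscaling} gives
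\[
M\le C\|\ell^{-A-1}\|_{L^p}+C\sum_{s\le\ell_1}s^{\eps-2/p}\,M .
\]
Choose $\ell_1$ so that the coefficient of $M$ on the right is at most $1/2$. The resulting bound does not depend on $\nu_0$.
\end{proof}

\section{The superdiffusive regime}\label{sc:super}

We now turn Theorem \ref{thm:poincare} into estimates on the Green function, and then on the process. In this section $\cZ\ge1$ denotes a random variable, which may depend on $\nu$ and change from line to line, all of whose moments are bounded uniformly in $\nu\in(0,1]$.

\begin{proposition}\label{pr:exit}
Let Assumption \ref{ass:H} hold and let $\nu\in(0,1]$. For all $y\in B(0,1)$ simultaneously, with $U=B(y,1)$,
\[
\cZ^{-1}\le E_y\tau_U\le\sup_{x\in U}E_x\tau_U\le\cZ .
\]
\end{proposition}
\begin{proof}
The Green function $g=G_{U'}(x,\cdot)$ of a disc $U'$ solves the adjoint equation away from $x$, so we use Section \ref{sc:poincare} with $-\psi$ in place of $\psi$. Testing the equation against truncations of $g$ gives $\cE(\{t<g<t'\})=t'-t$ for $0\le t<t'$. Hence
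\begin{equation}\label{eq:flux}
\cE(V)\le\osc_Vg\qquad\text{for open }V\subset U'\setminus\{x\}.
\end{equation}
Moreover, for all dyadic $q\subset B(0,10)$ of side $s\le1$, and every $g$ that solves the adjoint equation in the interior of $9q$,
\begin{equation}\label{eq:osc}
(\osc_qg)^2\le\cZ s^{-2/3}\cE(9q).
\end{equation}
For $s^H\ge\nu$ this follows from Theorem \ref{thm:poincare}, \eqref{eq:Rscaling} and a union bound, because $H<2/3$. For $s^H<\nu$ it follows from \eqref{eq:trivial}.

\emph{Upper bound.} Let $x\in U$ and $g=G_{B(y,4)}(x,\cdot)$. Suppose that the closure of $B(x',2r)$ lies in $B(y,4)\setminus\{x\}$, and put $\omega(\varrho)=\osc_{B(x',\varrho)}g$. Let $r\le\varrho<\varrho'\le2r$. Any two points of $B(x',\varrho)$ are joined by a chain of at most $Cr/s$ squares $q$ of side $s\asymp\varrho'-\varrho$, with $9q\subset B(x',\varrho')$. By \eqref{eq:osc} and \eqref{eq:flux},
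\[
\omega(\varrho)\le\big(\cZ rs^{-5/3}\omega(\varrho')\big)^{1/2}\le\tfrac12\omega(\varrho')+\cZ r(\varrho'-\varrho)^{-5/3}.
\]
Lemma \ref{lm:iteration} yields $\omega(r)\le\cZ r^{-2/3}$.

A point $x'\in U\setminus\{x\}$ can be joined to any point of $\partial B(y,2)$ by a chain of such discs $B(\cdot,r)$, with radii at least $c|x-x'|$ and at most $C$ discs of each dyadic size. By the maximum principle,
\begin{equation}\label{eq:green}
G_U(x,x')\le g(x')-\min_{\partial B(y,2)}g\le\cZ|x-x'|^{-2/3}.
\end{equation}
Integrating over $x'$ gives $E_x\tau_U\le\cZ$.

\emph{Lower bound.} Now let $g=G_U(y,\cdot)$. Its flux through $\partial B(y,1/2)$ is one, so a conjugate $v$ of $g$ changes by $\pm1$ along this circle. Cover the circle by squares of side $2^{-7}$. On each of them $\osc_qv\le C(1+|\psi(x_q)|)\Omega(q)$. By Theorem \ref{thm:poincare}, together with \eqref{eq:trivial} if the rescaled diffusivity exceeds one, we obtain
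\[
1\le\cZ\,\cE\big(\{1/4<|\cdot-y|<3/4\}\big).
\]
By \eqref{eq:flux}, $g$ exceeds some $\mu\ge\cZ^{-1}$ at a point outside $B(y,1/4)$. By the maximum principle, this point is connected to $y$ within $\{g>\mu\}$.

For small $s$, the set $\{g>\mu\}$ therefore meets at least $c/s$ squares $q\in\cD_s$ whose dilates $9q$ are disjoint and lie in $\{1/8<|\cdot-y|<1/2\}$. The total dissipation in this annulus is at most $\cZ$, by \eqref{eq:flux} and \eqref{eq:green}. So one of the squares satisfies $(\osc_qg)^2\le\cZ s^{1/3}$, by \eqref{eq:osc}. We choose $s$, with $1/s$ of the type $\cZ$, such that this is at most $\mu^2/4$. Then $g\ge\mu/2$ on $q$, and $E_y\tau_U=\int g\ge s^2\mu/2\ge\cZ^{-1}$.
\end{proof}

We are ready for the main result of the article. Recall that $z=2-H$ and $H_0>1/2$.

\begin{theorem}\label{thm:main}
Let $0<H<H_0$, let $X$ solve \eqref{eq:SDE}, and let $p>0$.
\begin{itemize}
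\item[(i)] There are random variables $\cZ_R$, $R\ge1$, with moments of all orders bounded uniformly in $R$, such that
\[
\cZ_R^{-1}R^z\le E_0\tau_{B(0,R)}\le\cZ_RR^z .
\]
\item[(ii)] There are $c,C>0$ such that, for all $t\ge1$,
\[
c\,t^{p/z}\le\mathbf E|X_t|^p\le\mathbf E\sup_{s\le t}|X_s|^p\le C\,t^{p/z}.
\]
\item[(iii)] For almost every $\psi$, $E_0\tau_{B(0,R)}=R^{z+o(1)}$ and $E_0\sup_{s\le t}|X_s|^p=t^{p/z+o(1)}$ as $R,t\to\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
\emph{Item (i).} This is Proposition \ref{pr:exit} combined with \eqref{eq:rescale}.

\emph{Item (ii), upper bound.} Write $X_t^*=\sup_{s\le t}|X_s|$. Put $r=t^{1/z}$, let $\lambda$ be a large integer and let $\Lambda=\lambda^{1/4}$. We use Proposition \ref{pr:exit}, \eqref{eq:rescale}, stationarity and a union bound over $C\lambda^2$ discs. With overwhelming probability in $\lambda$, uniformly in $t$, every $y\in B(0,\lambda r)$ satisfies
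\[
t/\Lambda\le E_y\tau_{B(y,r)}\le\sup_xE_x\tau_{B(y,r)}\le\Lambda t .
\]
The Markov property gives $E_y\tau\le t'+P_y(\tau>t')\sup_xE_x\tau$ for $\tau=\tau_{B(y,r)}$ and every $t'>0$. Hence $P_y(\tau>t/(2\Lambda))\ge1/(2\Lambda^2)$.

To reach distance $\lambda r$, the process must make $\lambda$ successive displacements of size $r$. If $X^*_t\ge\lambda r$, at most $2\Lambda$ of them last longer than $t/(2\Lambda)$. By the strong Markov property and comparison with a binomial variable, this has probability at most $\exp(-c\lambda^{1/2})$. So $\mathbf P(X_t^*\ge\lambda t^{1/z})$ decays faster than every power of $\lambda$, uniformly in $t$.

\emph{Item (ii), lower bound.} By (i), $\mathbf P(X_t^*<R)\le CR^z/t$ for $R\ge1$. Hence $\|X^*_t\|\ge ct^{1/z}$ for large $t$, where $\|\cdot\|$ is the norm of $L^2(\mathbf P)$. The increments of $X$ are stationary by Remark \ref{rm:stationary}. So, for every large integer $k$ and all $t\ge1$,
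\[
c(kt)^{1/z}\le\|X_{kt}^*\|\le k\|X_t\|+\sqrt k\,\|X_t^*\|\le k\|X_t\|+C\sqrt k\,t^{1/z}.
\]
Since $1/z>1/2$, a fixed large $k$ gives $\|X_t\|\ge ct^{1/z}$. Together with the upper bound for $p=4$, the Paley--Zygmund inequality yields $\mathbf P(|X_t|\ge ct^{1/z})\ge c$. This proves the lower bound for every $p$.

\emph{Item (iii).} The statement on exit times and the upper bound on $E_0(X_t^*)^p$ follow from (i), (ii), the Borel--Cantelli lemma along dyadic values, and monotonicity. For the lower bound, note that $P_0(X_t^*\ge R)\ge1/2$ as soon as $t\ge2E_0\tau_{B(0,R)}$.
\end{proof}

\begin{corollary}\label{cor:diss}
Let $0<H<H_0$ and $\nu\in(0,1]$. Every solution of $\partial_ty=\cL_\nu y$ in the unit disc, with zero boundary values, satisfies $\|y(t)\|_{L^2}\le2e^{-t/\cZ}\|y(0)\|_{L^2}$, where the moments of $\cZ$ are bounded uniformly in $\nu$.
\end{corollary}
\begin{proof}
By Proposition \ref{pr:exit} and Markov's inequality, the killed semigroup has norm at most $1/2$ on $L^\infty$ at time $2\cZ$. It is a contraction on $L^1$. We interpolate and iterate.
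\end{proof}

\section{The trapping regime}\label{sc:trap}

For large $H$, a mollification of $\psi$ is almost conserved by the dynamics. Since the starting point is surrounded by barriers of $\psi$ at arbitrarily small scales, the particle falls behind the prediction \eqref{eq:pred}.

\begin{theorem}\label{thm:trap}
Let $2/3<H<1$, let $\alpha=(3H-2)/20$, and let $X$ solve \eqref{eq:SDE}. Then
\[
\lim_{t\to\infty}\mathbf P\Big(\sup_{s\le t}|X_s|>2\,t^{(1-\alpha)/z}\Big)=0 .
\]
\end{theorem}
\begin{proof}
Put $\delta=\alpha/H$, so that $3-2/H=20\delta$. By \eqref{eq:rescale} with $R=t^{1/z}$, it is enough to show that the diffusion generated by $\cL_\nu$ satisfies $\mathbf P(\sup_{s\le1}|X_s|>2\nu^\delta)\to0$ as $\nu\to0$.

Call $r$ a \emph{barrier} if $\psi\ge r^H$ on $\partial B(0,r)$. A given $r$ is a barrier with positive probability, because the Cameron--Martin space contains the smooth compactly supported functions (up to constants). The scalings $\psi\mapsto r^{-H}\psi(r\,\cdot)$ preserve $\mathbb P$, and they are mixing by \eqref{eq:cov}. By the ergodic theorem and scale invariance, with probability tending to one there is a barrier $r\in[\nu^{2\delta},\nu^\delta]$.

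Let $\psi_\ell$ be a mollification of $\psi$ at scale $\ell=\nu^{1/H}$. The field is locally H\"older continuous of every order less than $H$. So, with probability tending to one,
\[
|\psi-\psi_\ell|+\ell|\nabla\psi_\ell|\le\nu^{1-\delta}\le r^H/6\ \text{ on }B(0,1),\qquad|\psi|\le r^H/6\ \text{ on }B(0,\nu^{3\delta}).
\]
Fix a smooth $\Phi:\R\to[0,1]$ that equals $1$ on $(-\infty,1/3]$ and $0$ on $[2/3,\infty)$. Put $\chi=\Phi(r^{-H}\psi_\ell)$ on $U=B(0,r)$. Then $\chi\in C_c^\infty(U)$, and $\chi=1$ on $B(0,\nu^{3\delta})$. Since $\nabla\psi_\ell\cdot\nabla^\perp\chi=0$, we have $\cL_\nu\chi=\dv V$ with
\[
V=\nu\nabla\chi-(\psi-\psi_\ell)\nabla^\perp\chi,\qquad|V|\le C\nu^{2-2\delta}\ell^{-1}r^{-H}.
\]
By Lemma \ref{lm:exit}, the average of $P_x(\tau_U\le1)^2$ over $x\in B(0,\nu^{3\delta})$ is at most
\[
C\nu^{-6\delta}\,\nu^{3-2/H-4\delta}\,r^{-2H}\le C\nu^{6\delta}.
\]
Hence the average over this disc of $P_x(\sup_{s\le1}|X_s-x|>2\nu^\delta)$ tends to zero in probability. By the stationarity of $b$, its expectation is the probability that we had to estimate.
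\end{proof}

\begin{remark}\label{rm:threshold}
The range $H_0\le H\le2/3$ is left open. The decisive inequality in Proposition \ref{pr:det} is $2H<D$, where $D$ plays the role of a lower bound on the dimension of the level lines. Kondev and Henley \cite{KH} predict that this dimension is $(3-H)/2$. Inserting that value suggests a transition at $H=3/5$. This is only a conjecture.
\end{remark}

\appendix
\section{Results quoted from the literature}\label{app}

We collect here the classical statements used above.

\begin{theorem}[Gaussian concentration, \cite{Ledoux}]\label{thm:conc}
Let $Y$ be the almost surely finite supremum of a countable family of jointly Gaussian centred variables with variances at most $\sigma^2$. Then $\mathbb P(|Y-\E Y|\ge t)\le2\exp(-t^2/(2\sigma^2))$ for $t>0$.
\end{theorem}

\begin{theorem}[\cite{Aronson,Osada}]\label{thm:aronson}
Let $\psi$ be bounded and H\"older continuous on $\R^2$, and let $\nu>0$. Then $\cL_\nu$ has a continuous heat kernel with two-sided Gaussian bounds. It defines a diffusion with continuous paths, which is the limit in law of the diffusions with mollified $\psi$. For a disc $U$, the killed semigroup solves the Cauchy--Dirichlet problem in $U$, and its adjoint is obtained by replacing $\psi$ with $-\psi$. The Green function satisfies $-\cL_\nu^*G_U(x,\cdot)=\delta_x$ with zero boundary values, and $E_x\tau_U=\int_UG_U(x,x')\,\di x'$.
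\end{theorem}

\begin{theorem}[Sto\"{\i}low factorisation and Schauder regularity, {\cite[Chapters 5, 15, 16]{AIM}}]\label{thm:stoilow}
If $\psi$ is bounded and H\"older continuous in a square, every solution $F=(u,v)$ of \eqref{eq:pair} in the interior of that square is of class $C^1$, and it is the composition of a homeomorphism followed by a holomorphic function.
\end{theorem}

In particular a non-constant $F$ is open, so every non-trivial linear combination $\zeta$ of $u$ and $v$ satisfies the strong maximum principle. For all but countably many $t$, the set $\{\zeta=t\}$ is a one-dimensional topological manifold without closed loops. For almost every $t$ it crosses the boundary of a given smaller square transversally, by Sard's theorem in one variable.

\begin{theorem}[Phragm\'en--Brouwer property, {\cite[\S57]{Kur}}]\label{thm:PB}
Let $A,A'$ be disjoint closed subsets of a closed rectangle. If neither of them separates two given points, then $A\cup A'$ does not separate these points.
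\end{theorem}

\begin{lemma}[{\cite[Lemma 6.1]{Giusti}}]\label{lm:iteration}
Let $\omega\ge0$ be bounded on $[r,2r]$, and suppose that $\omega(\varrho)\le\frac12\omega(\varrho')+M(\varrho'-\varrho)^{-a}$ for $r\le\varrho<\varrho'\le2r$, where $M,a>0$. Then $\omega(r)\le C(a)Mr^{-a}$.
\end{lemma}

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.}, 99:419--453, 1999.

\bibitem{AKN} M.~Aizenman, H.~Kesten, and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111:505--531, 1987.

\bibitem{ABK1} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. \emph{Preprint arXiv:2404.01115}, 2024.

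\bibitem{ABK2} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Superdiffusion and anomalous regularization in self-similar random incompressible flows. \emph{Preprint}, 2026.

\bibitem{ABK3} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. \emph{Preprint arXiv:2610.12335}, 2026.

\bibitem{Aronson} D.~G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

\bibitem{AIM} K.~Astala, T.~Iwaniec, and G.~Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BCGL} J.-P. Bouchaud, A.~Comtet, A.~Georges, and P.~Le~Doussal. Anomalous diffusion in random media of any dimensionality. \emph{J. Physique}, 48:1445--1450, 1987.

\bibitem{BG} J.-P. Bouchaud and A.~Georges. Anomalous diffusion in disordered media: statistical mechanisms, models and physical applications. \emph{Phys. Rep.}, 195:127--293, 1990.

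\bibitem{CC} G.~Cannizzaro and K.~Chouk. Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. \emph{Ann. Probab.}, 46:1710--1763, 2018.

\bibitem{CHT} G.~Cannizzaro, L.~Haunschmid-Sibitz, and F.~Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.}, 50:2475--2498, 2022.

\bibitem{Cannon} J.~W. Cannon. The combinatorial Riemann mapping theorem. \emph{Acta Math.}, 173:155--234, 1994.

\bibitem{CMOW} G.~Chatzigeorgiou, P.~Morfe, F.~Otto, and L.~Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. \emph{Preprint arXiv:2212.14244}, 2022.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

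\bibitem{DD} F.~Delarue and R.~Diel. Rough paths and 1d SDE with a time dependent distributional drift: application to polymers. \emph{Probab. Theory Related Fields}, 165:1--63, 2016.

\bibitem{FIR} F.~Flandoli, E.~Issoglio, and F.~Russo. Multidimensional stochastic differential equations with distributional drift. \emph{Trans. Amer. Math. Soc.}, 369:1665--1688, 2017.

\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell. Random perturbations of Hamiltonian systems. \emph{Mem. Amer. Math. Soc.}, 109, 1994.

\bibitem{GGR} A.~Gandolfi, G.~Grimmett, and L.~Russo. On the uniqueness of the infinite cluster in the percolation model. \emph{Comm. Math. Phys.}, 114:549--552, 1988.

\bibitem{Giusti} E.~Giusti. \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.

\bibitem{HR} E.~Hess-Childs and K.~Rowan. Sharp pathwise nonuniqueness for additive SDEs. \emph{Preprint arXiv:2604.23883}, 2026.

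\bibitem{Isi} M.~B. Isichenko. Percolation, statistical topography, and transport in random media. \emph{Rev. Mod. Phys.}, 64:961--1043, 1992.

\bibitem{IR} E.~Issoglio and F.~Russo. SDEs with singular coefficients: the martingale problem view and the stochastic dynamics view. \emph{arXiv preprint}, 2022; version of February 2024.

\bibitem{KO} T.~Komorowski and S.~Olla. On the superdiffusive behavior of passive tracer with a Gaussian drift. \emph{J. Stat. Phys.}, 108:647--668, 2002.

\bibitem{KH} J.~Kondev and C.~L. Henley. Geometrical exponents of contour loops on random Gaussian surfaces. \emph{Phys. Rev. Lett.}, 74:4580--4583, 1995.

\bibitem{Kur} K.~Kuratowski. \emph{Topology, Vol.~II}. Academic Press, 1968.

\bibitem{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{Osada} H.~Osada. Diffusion processes with generators of generalized divergence form. \emph{J. Math. Kyoto Univ.}, 27:597--619, 1987.

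\bibitem{TV} B.~T\'oth and B.~Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.}, 147:113--131, 2012.

\end{thebibliography}

\end{document}
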